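\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\km}{\kappa_{\max}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Hypersurfaces of Constant Curvature]
{Hypersurfaces of Constant Curvature in Hyperbolic Space:
a Short Proof of the Guan--Spruck Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}\label{sec1}

This paper concerns the asymptotic Plateau problem in hyperbolic space
$\HH^{n+1}$. The data are a submanifold $\Gamma$ of the boundary at
infinity, a symmetric function $f$ and a number $\sigma\in(0,1)$. One asks
for a complete hypersurface $\Sigma$ with
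\begin{equation}\label{problem}
 f(\kappa[\Sigma])=\sigma,\qquad \partial\Sigma=\Gamma ,
\end{equation}
where $\kappa=(\kappa_1,\dots,\kappa_n)$ is the vector of hyperbolic
principal curvatures. We give a short proof of the existence and uniqueness
theorem of Guan and Spruck \cite[Theorem 1.2]{GS10}. The proof also shows
that two of its hypotheses are unnecessary.

Throughout, $\HH^{n+1}$ is the half-space $\{(x,y):x\in\R^n,\ y>0\}$ with
the metric $\bar g=y^{-2}(|dx|^2+dy^2)$, and
$\Gamma=\partial\Omega\times\{0\}$ for a bounded smooth domain
$\Omega\subset\R^n$. We take $n\ge2$; for $n=1$ the solution is a circular
arc.

Let $K\subset\R^n$ be an open symmetric convex cone containing the positive
cone. The symmetric function $f\in C^\infty(K)\cap C^0(\ol K)$ is subject
to the usual structure conditions:
\begin{gather}
 f_i:=\partial f/\partial\lambda_i>0\ \text{ in }K,\qquad
 f\text{ is concave in }K,\label{f1}\\
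 f>0\ \text{ in }K,\qquad f=0\ \text{ on }\partial K,\label{f2}\\
 f(1,\dots,1)=1,\qquad f(t\lambda)=tf(\lambda)\ \text{ for }t>0.\label{f3}
\end{gather}
Euler's identity, and the tangent plane inequalities at $(1,\dots,1)$ and
at $\lambda$, give
\begin{equation}\label{f4}
 \sum f_i\lambda_i=f,\qquad f\le\frac1n\sum\lambda_i,\qquad
 \sum f_i\ge1\qquad\text{in }K.
\end{equation}
In particular $|\lambda_i|\le n\max_j\lambda_j$ in $K$. Hence, by
\eqref{f2}, for each $M$ the set
\begin{equation}\label{KM}
 K_M=\{\lambda\in K:\ f(\lambda)\ge\sigma,\ \max\nolimits_j\lambda_j\le M\}
\end{equation}
is a compact subset of $K$.

A positive $C^2$ function $u$ is \emph{admissible} if the curvature vector
$\kappa[u]$ of its graph, oriented upward, lies in $K$. Writing
$f(\kappa[u])=G(D^2u,Du,u)$ turns \eqref{problem}, for graphs, into
\begin{equation}\label{D0}
 G(D^2u,Du,u)=\sigma,\ \ u>0\ \text{ in }\Omega,\qquad
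 u=0\ \text{ on }\partial\Omega .
\end{equation}
The main result is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\R^n$ be a bounded smooth domain whose boundary has
Euclidean mean curvature $\mathcal H_{\partial\Omega}\ge0$. Let $f$ satisfy
\eqref{f1}--\eqref{f3} and let $\sigma\in(0,1)$. Then \eqref{D0} has exactly
one admissible solution $u\in C^2(\Omega)\cap C^0(\ol\Omega)$. Its graph
$\Sigma$ is a complete solution of \eqref{problem} with
$|\kappa[\Sigma]|\le C$. Moreover $u\in C^\infty(\Omega)\cap C^1(\ol\Omega)$,
$u^2\in C^\infty(\Omega)\cap C^{1,1}(\ol\Omega)$, and
\begin{gather}
 \sqrt{1+|Du|^2}\le\frac1\sigma,\qquad u|D^2u|\le C\qquad\text{in }\Omega,
 \label{est}\\
 \sqrt{1+|Du|^2}=\frac1\sigma\qquad\text{on }\partial\Omega.\label{angle}
\end{gather}
\end{theorem}

In \cite{GS10} it is assumed in addition that
$\sigma>\sigma_0\approx0.3703$ and that, for some $\e_0>0$,
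\begin{equation}\label{extra}
 \lim_{R\to\infty}f(\lambda_1,\dots,\lambda_{n-1},\lambda_n+R)\ge1+\e_0
 \quad\text{uniformly near }(1,\dots,1).
\end{equation}
Guan and Spruck expected the restriction on $\sigma$ to be removable. Xiao
\cite{X} lowered the threshold to about $0.14$, and every $\sigma\in(0,1)$
is allowed when $K$ is the positive cone \cite{GS11,GSX}. For the higher
order mean curvatures, the full range was reached in special cases by Lu
\cite{Lu} and Wang \cite{W1,W2}, and in the remaining ones by Mei and Yan
\cite{MY}; see also \cite{W3}. These works use properties special to the
elementary symmetric functions, and they take the boundary second derivative
estimate from \cite{GS10}. The case of general $f$ is posed as a question in
\cite{MY}, and we know of no earlier answer.

As in \cite{GS10}, we avoid the degeneracy at $u=0$ by lifting the boundary
to height $\e$. For $s\in[\sigma,1]$ and $\e\in(0,1]$ consider
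\begin{equation}\label{De}
 G(D^2u,Du,u)=s\ \text{ in }\Omega,\qquad u=\e\ \text{ on }\partial\Omega .
\end{equation}

\begin{theorem}\label{approx}
Under the hypotheses of Theorem~\ref{main}, if $s=\sigma$ and $\e$ is small
enough, then \eqref{De} has a unique admissible solution
$u^\e\in C^\infty(\ol\Omega)$. It satisfies \eqref{est} and
$|\kappa[u^\e]|\le C$, with $C$ independent of $\e$.
\end{theorem}

Two observations shorten the proof.

The first is that the continuity method does not need an unconditional
boundary estimate for second derivatives, which is the hardest step of
\cite{GS10}. It is enough to assume that the largest principal curvature
satisfies $\km\le M+1$ and to deduce $\km\le M$. Under this assumption the
equation is uniformly elliptic at scale $\e$, and at that scale the solution
is nearly affine. The barrier from Hopf's lemma then gives $\km\le2$ on
$\partial\Omega$ for small $\e$, whatever $M$ is. This replaces the nonlinear
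barrier construction of \cite{GS10}, with its inequality of
Ivochkina--Lin--Trudinger type and its analysis of negative curvatures. It
makes no use of \eqref{extra}.

The second is that, if $d$ is the distance to $\partial\Omega$, then $d(x)/y$
is strictly convex in the hyperbolic metric where $d$ and $y$ are small and
comparable. Unlike $1/y$, it is also bounded there. We add a bounded function
of this kind to the usual test function for $\km$. It absorbs any fixed
multiple of $\sum f_i$, so the balancing of constants that produces
$\sigma_0$ is not needed.

The other ingredients are known. The approximation, the deformation in $s$,
the spherical barriers and the way mean convexity is used come from
\cite{GS10}. The intrinsic identities and the differential inequality for
the angle function come from \cite{GS11}. The quotient $\km/(\nu^{n+1}-a)$
goes back to Caffarelli, Nirenberg and Spruck \cite{CNS5}. Combining it with
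a convex weight and a splitting of the indices follows Sheng, Urbas and Wang
\cite{SUW}. We prove everything we need from these papers. Beyond linear
elliptic theory, we quote only the Evans--Krylov estimates and the standard
properties of functions of eigenvalues, both of which \cite{GS10} also uses.

Section~\ref{sec2} collects formulas, and Section~\ref{sec3} contains the
gradient and height estimates. In Section~\ref{sec4} the two theorems are
reduced to a boundary and a global curvature estimate. These are proved in
Sections~\ref{sec5} and~\ref{sec6}, independently of Section~\ref{sec4}.
Unless otherwise stated, $c$ and $C$ are positive constants depending only
on $\Omega$ and $\sigma$, and not on $s$ or $\e$.

\section{Formulas for vertical graphs}\label{sec2}

Let $\Sigma$ be the graph of $u>0$ and put $w=\sqrt{1+|Du|^2}$. The upward
Euclidean unit normal is $\nu=(-Du,1)/w$, and the hyperbolic one is
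$\mathbf n=u\nu$. We write
\[ \eta=\nu^{n+1}=1/w. \]
The hyperbolic and Euclidean principal curvatures are related by
$\kappa_i=u\kappa_i^e+\eta$. Thus the $\kappa_i$ are the eigenvalues of
\begin{equation}\label{A}
 A[u]=\{a_{ij}\}=\eta\,(I+u\,\gamma\,D^2u\,\gamma),\qquad
 \gamma=(I+Du\otimes Du)^{-1/2},
\end{equation}
and $G(D^2u,Du,u)=F(A[u])$, where $F(A)=f(\lambda(A))$. For admissible $u$,
\eqref{A} shows that
\begin{equation}\label{hess}
 \eta\ge\sigma\ \text{ and }\ \km\le M\quad\Longrightarrow\quad
 u|D^2u|\le C(1+M).
\end{equation}

We recall the standard facts about $F$. The symmetric matrices with
eigenvalues in $K$ form an open convex cone, which is preserved by adding
nonnegative matrices. On it $F$ is smooth and concave, and
$F^{ij}=\partial F/\partial a_{ij}$ equals $f_i\delta_{ij}$ at diagonal
matrices \cite{CNS3}. At $\operatorname{diag}(\kappa_1,\dots,\kappa_n)$ the
second derivatives of $F$ satisfy, for every symmetric matrix $B$,
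\begin{equation}\label{AG}
 -F^{ij,kl}B_{ij}B_{kl}\ge\sum_{i,j:\ \kappa_i\ne\kappa_j}
 \frac{f_i-f_j}{\kappa_j-\kappa_i}\,B_{ij}^2 ,
\end{equation}
and each term on the right is nonnegative \cite{An,Ge}. In particular, at
admissible functions $G$ is elliptic and is concave in $D^2u$.

Now let $u$ be a smooth admissible solution of $G=s$, and set
\[ T=\sum f_i\ge1,\qquad Q=\sum f_i\kappa_i^2 . \]
Let $\cL=G^{kl}\partial_k\partial_l+G^k\partial_k+G_u$ be the linearization
of $G$ at $u$. Differentiating the equation in $x_k$, and \eqref{A} in $u$,
we find
\begin{equation}\label{lin}
 \cL u_k=0,\qquad uG_u=s-\eta T\le s-\eta .
\end{equation}
No formula for $G^k$ will be needed.

We also use the elliptic operator $L=F^{ij}\nabla_i\nabla_j$ on $\Sigma$.
Here $\nabla$ is the connection of the induced hyperbolic metric, and
$F^{ij}$ is evaluated at the second fundamental form $h_{ij}$ in an
orthonormal frame $\tau_1,\dots,\tau_n$. We always choose the frame so that
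$h_{ij}=\kappa_i\delta_{ij}$ at the point considered. Write the Euclidean
unit vector $\tau_i/u$ as $(\xi_i,t_i)\in\R^n\times\R$. Then
\[ |\xi_i|\le1,\qquad t_i=\frac{\nabla_iu}{u},\qquad\sum t_i^2=1-\eta^2 . \]
The next identities are essentially those of \cite[Sections 2 and 4]{GS11}.

\begin{lemma}\label{identities}
For a smooth function $\varphi(x)$ and a constant $\beta$,
\begin{align}
 L\frac\varphi u&=\frac\varphi u\,(T-s\eta)-s\eta\,Du\cdot D\varphi
   +u\sum f_i\,D^2\varphi(\xi_i,\xi_i),\label{Lphi}\\
 Lu^\beta&=\beta u^\beta\Big(s\eta-T+(1+\beta)\sum f_it_i^2\Big),\label{Lu}\\
 \nabla_i\eta&=(\eta-\kappa_i)t_i,\qquad
 L\frac\eta u=\frac{s-\eta Q}{u},\label{Letau}\\
 L\eta&=s(1+\eta^2)-\eta(T+Q)+2\sum f_it_i^2(\eta-\kappa_i).\label{Leta}
\end{align}
\end{lemma}

\begin{proof}
The Christoffel symbols of $\bar g$ are
$y^{-1}(\delta_{ij}\delta_{k,n+1}-\delta_{jk}\delta_{i,n+1}
-\delta_{ik}\delta_{j,n+1})$. Hence the ambient Hessian of $\varphi(x)/y$ is
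$(\varphi/y)\bar g+y^{-1}D^2\varphi$. Its derivative along $\mathbf n$ is
$-\eta(\varphi/u+Du\cdot D\varphi)$, so on $\Sigma$
\[
 \nabla_i\nabla_j\frac\varphi u=\frac\varphi u\,\delta_{ij}
 +uD^2\varphi(\xi_i,\xi_j)
 -\eta\Big(\frac\varphi u+Du\cdot D\varphi\Big)h_{ij}.
\]
Since $F^{ij}h_{ij}=s$, this gives \eqref{Lphi}. The case $\varphi=1$ and the
chain rule give \eqref{Lu}.

Next, $\eta/u=-\mathbf n(1/y)$, and the ambient Hessian of $1/y$ is a
multiple of $\bar g$. The Weingarten equation therefore gives
$\nabla_i(\eta/u)=h_{ik}\nabla_k(1/u)$, which is the first formula in
\eqref{Letau}. Differentiate once more. By the Codazzi equation
$F^{ij}\nabla_jh_{ik}=\nabla_kF=0$, so
$L(\eta/u)=u^{-1}\sum f_i\kappa_i(1-\eta\kappa_i)$, which is the second.
Finally, \eqref{Leta} follows from the product rule
$uL(\eta/u)=L\eta-2\sum f_it_i\nabla_i\eta+\eta uL(1/u)$.
\end{proof}

\section{Gradient and height estimates}\label{sec3}

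In this section $\sigma\le s<1$. We put
\[ m=m(s)=\frac{\sqrt{1-s^2}}{s}\le\frac1\sigma,\qquad
 d(x)=\operatorname{dist}(x,\partial\Omega). \]
From now on, a \emph{solution of \eqref{De}} means one that is smooth and
admissible on $\ol\Omega$, and $\mathcal H_{\partial\Omega}\ge0$ is assumed.

\begin{lemma}[cf.\ {\cite[Theorem 3.1]{GS11}}]\label{Z}
For a smooth admissible solution of $G=s$, the function $Z=(\eta-s)/u$
satisfies $LZ\le0$.
\end{lemma}

\begin{proof}
From $\sum f_i(\kappa_i-s)^2\ge0$ we get $s^2-Q\le s^2(T-1)$. By
\eqref{Lphi} and \eqref{Letau},
\[ uLZ=\eta(s^2-Q)-s(T-1)\le-s(1-s\eta)(T-1)\le0.\qedhere \]
\end{proof}

\begin{proposition}\label{grad}
Every solution of \eqref{De} satisfies $u\ge\e$ and $\eta>s$ in $\Omega$.
Consequently $|Du|\le m$ and $G_u\le0$.
\end{proposition}

\begin{proof}
At an interior minimum of $u$ we would have $A[u]\ge I$, and so $s\ge1$.
Hence $u\ge\e$.

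By Lemma~\ref{Z}, $Z$ attains its minimum at some $x_0\in\partial\Omega$.
Suppose that $\eta(x_0)<s$, and let $e_n$ be the inner normal at $x_0$. At
this point $u_\alpha=0$ for $\alpha<n$ and $u_n>0$. By \eqref{A},
\[ 0\le u^2\,\partial_nZ=u_n(s-\eta-u\eta^3u_{nn})=u_n(s-a_{nn}), \]
so $a_{nn}\le s$. Since $u$ is constant on $\partial\Omega$,
\[ \sum_{\alpha<n}a_{\alpha\alpha}
 =(n-1)\,\eta\,(1-\e u_n\mathcal H_{\partial\Omega})<(n-1)s . \]
Thus $\operatorname{tr}A[u]<ns$, contrary to \eqref{f4}. Therefore $Z\ge0$.
As $Z>0$ at an interior maximum of $u$, the strong maximum principle gives
$Z>0$ in $\Omega$. The sign of $G_u$ follows from \eqref{lin}.
\end{proof}

The strict inequality $\eta>s$ yields a comparison principle, which we use
both for barriers and for uniqueness.

\begin{lemma}\label{comp}
Let $U$ be a bounded domain and let $u,v\in C^2(U)\cap C^0(\ol U)$ be
admissible solutions of $G=s$ in $U$. Suppose that at least one of them
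satisfies $\eta>s$ in $U$. If $v\le u$ on $\partial U$, then $v\le u$ in $U$.
\end{lemma}

\begin{proof}
At a positive interior maximum of $v-u$ we have $Dv=Du$ and $D^2v\le D^2u$.
The two functions have the same $\eta$ there, and $\eta>s$. With
$\theta=u/v\in(0,1)$, \eqref{A} gives
$A[u]\ge\theta A[v]+(1-\theta)\eta I$. Since $F$ is monotone and concave,
$s\ge\theta s+(1-\theta)\eta>s$, which is absurd.
\end{proof}

Fix $r>0$ so that $\Omega$ has an interior tangent ball of radius $r$ at
every boundary point.

\begin{lemma}\label{height}
Every solution of \eqref{De} satisfies
\begin{gather}
 \frac\sigma4(\e+md)\le u\le\e+md\qquad\text{in }\Omega,\label{h1}\\
 u\ge\e+md-Cd(\sqrt\e+d)\qquad\text{where }d\le r.\label{h2}
\end{gather}
\end{lemma}

\begin{proof}
The upper bound follows from $|Du|\le m$. For the lower bounds we apply
Lemma~\ref{comp} to the spherical caps
\[ v(x)=\sqrt{R^2-|x-p|^2}-sR , \]
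whose principal curvatures all equal $-v/R+(v+sR)/R=s$.

Given $p\in\Omega$, take $R=d(p)/\sqrt{1-s^2}$. Then $v=0$ on
$\partial B_{d(p)}(p)$, so $u(p)\ge(1-s)R\ge\sigma m\,d(p)/2$. Together with
$u\ge\e$ this proves \eqref{h1}.

Given $x$ with $0<d=d(x)\le r$, choose $B_r(p)\subset\Omega$ with
$|x-p|=r-d$. Define $R\ge r$ by $R^2=r^2+(sR+\e)^2$, so that $v=\e$ on
$\partial B_r(p)$. The inequality $u(x)\ge v(x)$ can be written as
$(u-\e)(2sR+u+\e)\ge d(2r-d)$. Also
$r/R=\sqrt{1-(s+\e/R)^2}\ge\sqrt{1-s^2}-\sqrt{2\e/r}$. Using
$u\le\e+d/\sigma$, we obtain
\[
 \frac{u-\e}{d}\ge\frac rR\cdot\frac{1-d/(2r)}{s+(u+\e)/(2r)}
 \ge m-C(\sqrt\e+d).\qedhere
\]
\end{proof}

\section{The continuity method and the passage to the limit}\label{sec4}

In the last two sections we prove the following facts about solutions of
\eqref{De} with $\sigma\le s<1$.
\begin{itemize}
\item[(a)] For each $M$ there is $\e_1(M)>0$ such that, if $\e\le\e_1(M)$ and
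$\km\le M$ in $\Omega$, then $\km\le2$ on $\partial\Omega$
(Theorem~\ref{bdry}).
\item[(b)] $\max_{\ol\Omega}\km\le C_0(1+\max_{\partial\Omega}\km)$, where
$C_0\ge1$ depends only on $\Omega$ and $\sigma$ (Theorem~\ref{global}).
\end{itemize}

We use the Evans--Krylov and Schauder estimates in the following standard
form; see \cite{CKNS} and \cite[Sections 17.4 and 17.8]{GT}. Suppose $u$ is
a smooth solution of $G=s$ on the closure of a bounded smooth domain, and
$(D^2u,Du,u)$ stays in a compact subset of the admissible set, on which $G$
is smooth, elliptic and concave in $D^2u$. Then each interior $C^k$ norm of
$u$ is bounded in terms of $k$, $G$, the compact set and the domains involved.
If $u$ is constant on the boundary, these bounds hold up to the boundary.

\begin{proof}[Proof of Theorem~\ref{approx}]
First put $M=3C_0$, and then fix $\e\le\e_1(M+1)$. Let $S$ be the set of
$s\in[\sigma,1]$ for which \eqref{De} has a solution with $\km\le M$. The
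constant $u\equiv\e$ has $\kappa_i=1$, so $1\in S$. For $s=1$ we always use
this solution; it has $G_u\le0$ by \eqref{lin}.

The set $S$ is closed. Indeed, the solutions in question have
$\e\le u\le C$, $|Du|\le1/\sigma$ and $\kappa[u]\in K_M$. By \eqref{KM} and
\eqref{hess} the estimates just quoted apply, so these solutions form a
precompact family in $C^\infty(\ol\Omega)$. Their limits again have
$\kappa\in K_M$.

The set $S$ is open in $[\sigma,1]$. Let $s\in S$. Since $G_u\le0$, the
operator $\cL$ with zero boundary values is an isomorphism from
$C^{2,\alpha}$ to $C^\alpha$. For $s'<1$ close to $s$, the implicit function
theorem gives an admissible solution with $\km\le M+1$, which is smooth by
Schauder theory. By (a) it has $\km\le2$ on $\partial\Omega$. By (b) it then
has $\km\le3C_0=M$ in $\Omega$, so $s'\in S$.

Hence $\sigma\in S$. The estimates follow from Proposition~\ref{grad} and
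\eqref{hess}, and uniqueness follows from Lemma~\ref{comp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Now $m=m(\sigma)>0$. The functions $u^\e$ are uniformly Lipschitz, have
$\kappa[u^\e]\in K_M$, and satisfy $u^\e\ge\sigma md/4$. By the interior
estimates, along a sequence $\e\to0$ they converge in $C^0(\ol\Omega)$ and in
$C^\infty_{\rm loc}(\Omega)$. The limit $u$ is an admissible solution of
\eqref{D0} which satisfies $\kappa[u]\in K_M$ and \eqref{est}. Its graph is
closed in $\HH^{n+1}$, hence complete. The matrix
$D^2(u^2)=2uD^2u+2Du\otimes Du$ is bounded, so $u^2\in C^{1,1}(\ol\Omega)$.

Near $\partial\Omega$, the function $z=u-md$ satisfies $|z|\le Cd^2$ by
Lemma~\ref{height}, and $|D^2z|\le C/d$ by \eqref{est}. Taylor's formula with
step $d^{3/2}$ gives $|Dz|\le C\sqrt d$. Thus $u\in C^1(\ol\Omega)$ and
$|Du|=m$ on $\partial\Omega$, which is \eqref{angle}.

Finally, $Z=(\eta-\sigma)/u$ is nonnegative, and it is positive where $u$ is
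maximal. By Lemma~\ref{Z} and the strong maximum principle, $\eta>\sigma$ in
$\Omega$. Lemma~\ref{comp}, applied in both directions, shows that any
admissible solution of \eqref{D0} in $C^2(\Omega)\cap C^0(\ol\Omega)$
equals $u$.
\end{proof}

\section{Second derivatives on the boundary}\label{sec5}

In this section we prove (a). The assumed bound $M$ affects how small $\e$
must be, but it does not appear in the conclusion.

\begin{theorem}\label{bdry}
For every $M$ there is $\e_1=\e_1(M,\Omega,\sigma,f)\in(0,1]$ with the
following property. If $u$ solves \eqref{De} with $\sigma\le s<1$ and
$\e\le\e_1$, and $\km\le M$ in $\Omega$, then $\km\le2$ on $\partial\Omega$.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of solutions with $\e\to0$,
$s\to s_*\in[\sigma,1]$ and $\km\le M$, each having $\km>2$ at some boundary
point. We omit the index of the sequence. In this proof constants may depend
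also on $M$ and $f$, but not on that index.

Move the boundary point to the origin, with inner normal $e_n$, and put
\[ v(x)=u(\e x)/\e,\qquad U_R=B_R(0)\cap\e^{-1}\Omega . \]
Then $A[v](x)=A[u](\e x)$, so $v$ solves $G=s$. For small $\e$ we have
$U_2=\{x\in B_2:x_n>\rho(x')\}$, where $x'=(x_1,\dots,x_{n-1})$,
$\rho(0)=0$, $D\rho(0)=0$, and $\rho\to0$ in $C^3$.

On $U_2$ we have $1\le v\le C$, $|Dv|+|D^2v|\le C$ and $\kappa[v]\in K_M$.
Hence the linearization $\cL$ at $v$ is uniformly elliptic with bounded
coefficients, uniformly along the sequence.

Let $m_*=m(s_*)$. By Lemma~\ref{height}, $z=v-1-m_*x_n\to0$ uniformly on
$U_2$. For $x\in U_1$ and a unit vector $\xi$ with $\xi_n\ge\frac12$,
Taylor's formula gives $|\xi\cdot Dz(x)|\le2t^{-1}\sup_{U_2}|z|+Ct$ for
$0<t<1$. Such vectors span $\R^n$, so
\begin{equation}\label{C1}
 Dv\to m_*e_n\quad\text{uniformly on }\ol{U_1}.
\end{equation}

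Fix $\alpha<n$. As in \cite{CNS1}, consider the tangential derivative
$\psi=v_\alpha+\rho_\alpha v_n$, which vanishes on $\{x_n=\rho\}$. By
\eqref{C1}, $\psi\to0$ uniformly on $\ol{U_1}$. Put $\cL'=\cL-G_u$. Since
$\cL v_k=0$,
\[
 \cL'\psi=2G^{kl}\rho_{\alpha k}v_{nl}+v_n\cL'\rho_\alpha-G_u\psi\to0
 \quad\text{uniformly on }U_1 .
\]
We compare $\psi$ with Hopf's barrier
\[ b(x)=e^{-\mu}-e^{-\mu|x+e_n|^2}. \]
For small $\e$ we have $x_n\ge-|x|^2/4$ on $\ol{U_1}$, and so
$1+|x|^2/2\le|x+e_n|^2\le4$ there. If $\mu$ is fixed large enough, uniform
ellipticity gives $\cL'b\le-c$ in $U_1$. Moreover $b\ge0$ on $\ol{U_1}$, and
$b\ge c$ on $\ol{U_1}\cap\partial B_1$. The maximum principle yields
$|\psi|\le\delta b$ in $U_1$, with constants $\delta\to0$. Since
$\psi(0)=b(0)=0$,
\[ |v_{\alpha n}(0)|=|\psi_n(0)|\le\delta\,b_n(0)\to0 . \]
The boundary condition gives directly
$v_{\alpha\beta}(0)=-v_n(0)\rho_{\alpha\beta}(0)\to0$ for $\alpha,\beta<n$.

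At the origin $\gamma$ is diagonal, and $\eta\to s_*$ by \eqref{C1}. So along
a subsequence $A[v](0)\to\operatorname{diag}(s_*,\dots,s_*,\lambda)$ for some
$\lambda$. As $K_M$ is compact, $(s_*,\dots,s_*,\lambda)\in K$, and
\[ f(s_*,\dots,s_*,\lambda)=s_*=f(s_*,\dots,s_*,s_*). \]
Since $f_n>0$ and $K$ is convex, $\lambda=s_*$. Thus $\km(0)\to s_*\le1$,
contradicting $\km(0)>2$.
\end{proof}

\section{The global curvature estimate}\label{sec6}

It remains to prove (b). No bound on the curvature is assumed here.

\begin{theorem}\label{global}
There is $C_0=C_0(\Omega,\sigma)$ such that every solution of \eqref{De} with
$\sigma\le s<1$ and $0<\e\le1$ satisfies
\[ \max_{\ol\Omega}\km\le C_0\Big(1+\max_{\partial\Omega}\km\Big). \]
\end{theorem}

We begin with the weight described in the introduction.

\begin{lemma}\label{weight}
On the graph of such a solution there is a smooth function $\Phi$ with
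\[ |\Phi|+|\nabla\Phi|\le C,\qquad L\Phi\ge T-C . \]
\end{lemma}

\begin{proof}
Fix $\tilde d\in C^\infty(\ol\Omega)$, positive in $\Omega$ and equal to $d$
near $\partial\Omega$. Let
\[ \chi=\frac{\e+m\tilde d}{u}. \]
By \eqref{h1}, $c\le\chi\le C$ and $u\le C$. Hence
$\nabla_i\chi=mD\tilde d\cdot\xi_i-\chi t_i$ is bounded, and \eqref{Lphi}
gives
\[ L\chi\ge(c-Cu)T-C . \]
To remove the term $CuT$, take $\beta=\sigma^2$ in \eqref{Lu}. Since
$\sum f_it_i^2\le(1-\sigma^2)T$,
\[ -Lu^\beta\ge\beta u^\beta(\sigma^4T-1). \]
As $u$ is bounded and $\beta<1$, there is $B=B(\Omega,\sigma)$ with
$B\beta\sigma^4u^\beta\ge Cu$. Both $u^\beta$ and
$\nabla_iu^\beta=\beta u^\beta t_i$ are bounded, so
$\Phi=(\chi-Bu^\beta)/c$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Let $a=\sigma/2$. By Proposition~\ref{grad}, $a\le\eta-a\le1$, and so
$\eta/(\eta-a)\ge1+a$. From \eqref{Leta}, $T\ge1$ and
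$\sum f_i|\kappa_i|\le\sqrt{TQ}$ we get
\begin{equation}\label{g1}
 -\frac{L\eta}{\eta-a}\ge(1+a)Q-C\big(T+\sqrt{TQ}\big)
 \ge\Big(1+\frac a2\Big)Q-C_1T .
\end{equation}
Put $N=C_1+1$ and
\[ W=\log\km-\log(\eta-a)+N\Phi . \]
The last two terms are bounded. If $W$ attains its maximum on the boundary,
the theorem follows. It therefore suffices to bound $\km$ at an interior
maximum point $X_0$ of $W$.

Choose the frame at $X_0$ with $\kappa_1=\km$, and extend it by parallel
transport along geodesics from $X_0$. We may assume $\kappa_1\ge1$. Since
$h_{11}\le\km$ with equality at $X_0$, replacing $\km$ by $h_{11}$ in $W$
gives a smooth function with a local maximum at $X_0$. All that follows is
computed at $X_0$. Set
\[ p_i=\frac{\nabla_ih_{11}}{\kappa_1},\qquad
 q_i=\frac{\nabla_i\eta}{\eta-a},\qquad
 E=-\frac1{\kappa_1}F^{ij,kl}\nabla_1h_{ij}\nabla_1h_{kl}. \]
The first and second derivative tests read
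\begin{gather}
 p_i=q_i-N\nabla_i\Phi,\label{g2}\\
 0\ge\frac{Lh_{11}}{\kappa_1}-\frac{L\eta}{\eta-a}+NL\Phi
   -\sum f_i(p_i^2-q_i^2).\label{g3}
\end{gather}
The Gauss and Codazzi equations in curvature $-1$ give
\[ \nabla_i\nabla_ih_{11}=\nabla_1\nabla_1h_{ii}
 +(\kappa_1\kappa_i-1)(\kappa_1-\kappa_i). \]
Differentiating $F=s$ twice gives
$\sum f_i\nabla_1\nabla_1h_{ii}=\kappa_1E$. Hence
\[ Lh_{11}=\kappa_1E+s(1+\kappa_1^2)-\kappa_1(T+Q). \]
Insert this, \eqref{g1} and Lemma~\ref{weight} into \eqref{g3}. By the choice
of $N$ the multiples of $T$ cancel, leaving
\begin{equation}\label{g4}
 0\ge\sigma\kappa_1-C+\frac a2Q+E-\sum f_i(p_i^2-q_i^2).
\end{equation}

Let $J=\{i:f_i\kappa_1^2>4Q\}$. If $i\in J$, then $f_i>4f_1$ because
$Q\ge f_1\kappa_1^2$, and $|\kappa_i|<\kappa_1/2$ because
$Q\ge f_i\kappa_i^2$. By \eqref{AG} and the Codazzi equation
$\nabla_1h_{1i}=\kappa_1p_i$,
\[
 E\ge2\kappa_1\sum_{i\in J}\frac{f_i-f_1}{\kappa_1-\kappa_i}\,p_i^2
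 \ge\sum_{i\in J}f_ip_i^2 .
\]
If $i\notin J$, then $f_i\le4Q/\kappa_1^2$. Also $|q_i|\le C\kappa_1$ by
\eqref{Letau}, and $|p_i-q_i|\le C$ by \eqref{g2}. So
$f_i(p_i^2-q_i^2)\le CQ/\kappa_1$ for these indices. Now \eqref{g4} becomes
\[ 0\ge\sigma\kappa_1-C+\Big(\frac a2-\frac C{\kappa_1}\Big)Q , \]
which bounds $\kappa_1$ in terms of $\Omega$ and $\sigma$. This proves
Theorem~\ref{global}, and with it Theorems~\ref{main} and~\ref{approx}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} B. Andrews, \emph{Contraction of convex hypersurfaces in
Euclidean space}, Calc. Var. Partial Differential Equations \textbf{2}
(1994), 151--171.

\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck,
\emph{The Dirichlet problem for nonlinear second-order elliptic equations II.
Complex Monge--Amp\`ere, and uniformly elliptic, equations}, Comm. Pure Appl.
Math. \textbf{38} (1985), 209--252.

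\bibitem{CNS1} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet
problem for nonlinear second-order elliptic equations I. Monge--Amp\`ere
equation}, Comm. Pure Appl. Math. \textbf{37} (1984), 369--402.

\bibitem{CNS3} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet
problem for nonlinear second-order elliptic equations III. Functions of the
eigenvalues of the Hessian}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem{CNS5} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{Nonlinear
second-order elliptic equations V. The Dirichlet problem for Weingarten
hypersurfaces}, Comm. Pure Appl. Math. \textbf{41} (1988), 47--70.

\bibitem{Ge} C. Gerhardt, \emph{Closed Weingarten hypersurfaces in Riemannian
manifolds}, J. Differential Geom. \textbf{43} (1996), 612--641.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial
Differential Equations of Second Order}, 2nd ed., Springer, 1983.

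\bibitem{GS10} B. Guan and J. Spruck, \emph{Hypersurfaces of constant
curvature in hyperbolic space II}, J. Eur. Math. Soc. \textbf{12} (2010),
797--817; arXiv:0810.1781.

\bibitem{GS11} B. Guan and J. Spruck, \emph{Convex hypersurfaces of constant
curvature in hyperbolic space}, Surveys in Geometric Analysis and Relativity,
Adv. Lect. Math. \textbf{20} (2011), 241--257; arXiv:1010.4008.

\bibitem{GSX} B. Guan, J. Spruck and L. Xiao, \emph{Interior curvature
estimates and the asymptotic Plateau problem in hyperbolic space},
J. Differential Geom. \textbf{96} (2014), 201--222.

\bibitem{Lu} S. Lu, \emph{On the asymptotic Plateau problem in hyperbolic
space}, arXiv:2206.00161.

\bibitem{MY} X. Mei and J. Yan, \emph{The asymptotic Plateau problem for
hypersurfaces of constant $H_k$ curvature in hyperbolic space},
arXiv:2609.01104.

\bibitem{SUW} W. Sheng, J. Urbas and X.-J. Wang, \emph{Interior curvature
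bounds for a class of curvature equations}, Duke Math. J. \textbf{123}
(2004), 235--264.

\bibitem{W1} B. Wang, \emph{Hypersurfaces of constant scalar curvature in
hyperbolic space with prescribed asymptotic boundary at infinity},
arXiv:2408.07656.

\bibitem{W2} B. Wang, \emph{Curvature estimates for hypersurfaces of constant
curvature in hyperbolic space II}, arXiv:2505.00760.

\bibitem{W3} B. Wang, \emph{Hypersurfaces of constant higher order mean
curvature in hyperbolic space with prescribed asymptotic boundary at
infinity}, arXiv:2609.01565.

\bibitem{X} L. Xiao, \emph{Curvature flow of complete hypersurfaces in
hyperbolic space}, arXiv:1110.3000.

\end{thebibliography}

\end{document}
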